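\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\K}{\mathcal K}\newcommand{\Q}{\mathcal Q}\newcommand{\A}{\mathfrak a}
\newcommand{\st}[2]{\par\medskip\noindent{\bf #1.} \ {\it #2}\par\medskip}
\newcommand{\no}[1]{\par\smallskip\noindent{\bf #1.} \ }
\newcommand{\demo}{\noindent{\it Proof.} \ }

\title[Cantor spectrum for trigonometric polynomial potentials]{On the spectra of difference Schr\"odinger equations with trigonometric polynomial potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the equation $\psi(x+\alpha)+\psi(x-\alpha)+v(x)\psi(x)=E\psi(x)$ and prove that its spectrum is a Cantor set for every nonconstant real trigonometric polynomial $v$ and every $\alpha$ of bounded type. There is no condition on the degree, the size or the symmetry of $v$, and no parameters are excluded. The proof uses monodromization. An interval in the spectrum would produce a compact invariant set of monodromy matrices with positive entropy, and we reach a contradiction by moving along its unstable manifolds.
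\end{abstract}
\maketitle

\section{Introduction: definitions and main results}

This paper concerns the difference Schr\"odinger equation
\begin{equation}\label{eq}
\psi(x+\alpha)+\psi(x-\alpha)+v(x)\psi(x)=E\psi(x),\qquad x\in\R,
\end{equation}
where $\alpha$ is irrational and $v$ is a real $1$-periodic trigonometric polynomial. Its spectrum $\Sigma$ in $L^2(\R)$ is also the spectrum of each lattice operator $u_{n+1}+u_{n-1}+v(x+n\alpha)u_n$.

Buslaev and Fedotov \cite{BF} attached to \eqref{eq} a sequence of monodromy matrices. They proposed to read the Cantor structure of $\Sigma$ from the resulting dynamical system. We do this when $\alpha$ has \emph{bounded type}, that is, bounded partial quotients. This class contains the golden mean and all other quadratic irrationals.

\st{Theorem 1.1}{Let $v$ be a nonconstant real trigonometric polynomial, and let $\alpha$ be of bounded type. Then $\Sigma$ is a Cantor set.}

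For $v=2\lambda\cos2\pi x$, Cantor spectrum is the Ten Martini Problem. It was solved for all irrational $\alpha$ by Avila and Jitomirskaya \cite{AJ}, after work of Puig \cite{Pu} and others. Ge, Jitomirskaya and You \cite{GJY1} extended this to operators of Type~I, for which the slope of the complexified Lyapunov exponent jumps by one at its first turning point. Intervals of positive Lyapunov exponent are excluded for all nonconstant analytic $v$ in \cite{GJY2,HSY,WX}, following Goldstein and Schlag \cite{GS2}. Cantor spectrum for prevalent potentials is proved in \cite{WX}; see also \cite{Typ}.

For a given $v$, these results leave the subcritical energies with a multiple first turning point. That is the case treated here. Analyticity of $v$ is not enough for it: Argentieri and Avila have announced analytic potentials with intervals in the spectrum (see \cite{GJY2}). Our proof uses the bound on the partial quotients throughout, and we make no claim for other $\alpha$.

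\subsection{Notations and agreements}
\no1 We write $z=e^{2\pi ix}$, $q=e^{2\pi i\alpha}$, $\epsilon=\log|z|$, $\Lambda=\Z+\alpha\Z$, and
$$D(w)=\diag(e^{2\pi iw},e^{-2\pi iw}),\qquad L_0(w)=2\pi|\im w|.$$
All frequencies lie in $(0,1)$ and have bounded type, so $|q^k-1|\ge c/|k|$ for $k\neq0$. The letters $c,C$ denote positive constants.

\no2 A cocycle is a holomorphic function $A(z)\in SL(2,\C)$. Its iterates are $A_k(z)=A(q^{k-1}z)\cdots A(z)$, and $L(\epsilon)$ is its Lyapunov exponent on the circle $\log|z|=\epsilon$. For $\mu=l+k\alpha\in\Lambda$ we put $k(\mu)=k$ and $A_\mu(x)=A_k(z)$. A change of gauge replaces $A$ by $g(qz)^{-1}A(z)g(z)$.

\subsection{Known facts}
\no{F1} \cite{Av,AJS,BJ}. The function $L(\epsilon)$ is convex and piecewise linear with integer slopes. Its breakpoints, counted with the jump of the slope, are the \emph{turning points}. A circle with $L>0$ is uniformly hyperbolic if and only if it is not a turning point; we call such circles \emph{hyperbolic}. The exponent is jointly continuous in $(\alpha,A)$ at irrational $\alpha$. In holomorphic families it is plurisubharmonic in $\log z$ and the parameter.

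On an annulus of hyperbolic circles with slope $j$, the two invariant lines are holomorphic in $z$ and $A$. Solving a scalar homological equation, one finds a frame in which $A=\diag(e^{a_j}z^j,e^{-a_j}z^{-j})$. The number $a_j$ is defined modulo $2\pi i\Lambda$. It is locally holomorphic in $A$, and $\re a_j=L-j\epsilon$.

\no{F2} \cite{BJ}. For $\delta>0$ and large $n$ one has $\|A_n\|\le e^{n(L+\delta)}$. On each circle, $\|A_n\|\ge e^{n(L-\delta)}$ outside a set of measure $e^{-cn}$. Both estimates are uniform on compact sets of cocycles. The proofs in \cite{BJ} do not use the Schr\"odinger form of $A$.

\no{F3} (Grauert, Cartan; see \cite{Fo}.) A holomorphic $SL(2,\C)$-bundle over the product of a disc or an annulus with a disc is trivial. Near any given gluing map, a trivialization on a slightly smaller domain can be chosen holomorphic in the gluing map. In particular, this applies to solutions of $\Psi(x+\beta)=G(x)\Psi(x)$ in a horizontal strip.

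\no{F4} (Kiselman \cite{Ki}.) If $u(w,\sigma)$ is plurisubharmonic, bounded below and independent of $\im\sigma$, then $\inf_\sigma u$ is plurisubharmonic in $w$.

\no{F5} \cite{GJY2,HSY,WX}. The Lyapunov exponent of \eqref{eq} vanishes on the interior of $\Sigma$.

\subsection{Linearizable families}
A \emph{family of order} $d\ge1$ is a cocycle $A(z,w)$, holomorphic for $|z|<e^h$ and $w$ in a disc $\Omega$ with real centre, such that $A(0,w)=D(w)$ and
$$L(\epsilon,w)=L_0(w)+\sum_{j=1}^d(\epsilon-\gamma_j(w))^+,\qquad\gamma_1\le\dots\le\gamma_d<h.$$
The $\gamma_j$ are continuous. We put $\Gamma_j=\gamma_1+\dots+\gamma_j$.

The family is \emph{linearizable} if the equation $A(z,w)B(z,w)=B(qz,w)D(w)$ has a formal solution $B=1+\sum_{k\ge1}B_k(w)z^k$ with all $B_k$ holomorphic in $\Omega$. In other words, the Bloch solutions have no poles at the resonances $2w\in\Lambda$.

An integer vector $(n_j)$ is \emph{admissible} on an open set $U$ if $\sum n_j=0$, and $\gamma_j<\gamma_{j+1}$ on $U$ whenever $n_j\ne n_{j+1}$. Consider the condition
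\begin{itemize}
\item[(N)] if $U\subset\Omega\setminus\R$ is open and nonempty, $(n_j)$ is admissible on $U$, and $\sum n_j\gamma_j-bL_0$ is constant on $U$, then the number $b$ is zero or transcendental.
\end{itemize}

\st{Theorem 1.2}{No linearizable family satisfies {\rm (N)}.}

An interval in $\Sigma$ would give such a family, so Theorem 1.1 follows.

\subsection{The plan of the paper}
Section 2 defines the monodromization of families. It is a version of the procedure of \cite{BF}, written with the commuting pairs of \cite{AK}. There we also show that $\gamma_1$ is superharmonic, by an argument familiar from Siegel discs.

Section 3 proves that the monodromized families stay in a compact set. We use Szeg\H o--Widom determinants and the Grassmannian of \cite{PS}. Spectral factorization is also applied to cocycles in \cite{Inv}.

Section 4 proves unique continuation for linear relations between turning points. It builds on the study of zeros of determinants in \cite{GS1}.

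In Section 5, a counterexample of least order to Theorem 1.2 produces a compact set invariant under monodromization. In Section 6 we show that this set carries entropy, and we deform its elements along an unstable manifold. That step adapts ideas of Ma\~n\'e \cite{Ma} and of Ledrappier and Young \cite{LY}. The deformation separates the turning points and lowers the order. Section 7 concludes, starting from Kotani theory as in \cite{AJ}.

\section{Linearizable families and their monodromization}
\subsection{Bloch solutions near $z=0$}

\st{Lemma 2.1}{{\rm (i)} The function $L_0-\Gamma_j$ is subharmonic. It is harmonic where $\gamma_j<\gamma_{j+1}$, and everywhere if $j=d$.

{\rm (ii)} For a linearizable family, $B$ is holomorphic in $\{|z|<e^{\gamma_1(w)}\}$, and $\gamma_1$ is superharmonic in $\Omega$.

{\rm (iii)} A locally uniform limit of linearizable families, with a common bound on the partial quotients, is linearizable.}

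\demo We have $L_0-\Gamma_j=\min_\epsilon(L-j\epsilon)$, so (i) follows from F4 and F1.

The coefficients of $B$ satisfy
\begin{equation}\label{rec}
DB_k-q^kB_kD=-\sum_{j\ge1}\widehat A_jB_{k-j},
\end{equation}
where $\widehat A_j$ are the Taylor coefficients of $A$. Take a contour in $\Omega$ that crosses $\R$ vertically, at points $\rho$ with $\operatorname{dist}(2\rho+k\alpha,\Z)\ge c/k^2$ for all $k\ne0$. The points $j\alpha$, $j\le k$, are $c/k$-separated modulo $1$. So on the contour the product of the first $k$ divisors in \eqref{rec} is at least $C^{-k}$. Hence $\|B_k\|\le C^k$ on the contour and inside it. This bound is uniform, which gives (iii).

For nonreal $w$, all circles with $\epsilon<\gamma_1$ are hyperbolic with slope zero. By F1, $B$ continues to $|z|<e^{\gamma_1}$. It continues no further, because $L=L_0$ wherever $B$ converges. Thus the upper regularization of $\limsup k^{-1}\log\|B_k\|$ is subharmonic and equals $-\gamma_1$ almost everywhere. Since $\gamma_1$ is continuous, they agree everywhere. Hartogs' lemma now gives (ii). \qed

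\smallskip
Let $\lambda=l+k\alpha\in\Omega$. The frame $B\diag(z^k,z^{-k})$ reduces $A$ to $D(w-\lambda)$. Use it to glue a small disc to the punctured disc, and apply F3. We obtain a linearizable family with parameter $w-\lambda$ that is gauge equivalent to $A$ for $z\ne0$. We call it $A$ \emph{recentred at} $\lambda$.

\subsection{Monodromized families}
Let $\beta_0=1$, $\beta_1=\alpha$, $\beta_2,\dots$ be the remainders in Euclid's algorithm. Fix $n$, and put $\beta=\beta_n$, $\beta'=\beta_{n+1}$ and $k=k(\beta)$. Then $\beta,\beta'$ is a basis of $\Lambda$, and $|k|,|k(\beta')|\le C/\beta$.

Let $A$ be linearizable, let $\rho\in\Omega$ be real, and let $l$ be an integer nearest to $k\rho$. The function
$$F=B\,D\bigl((kw-l)x/\beta\bigr)$$
solves $\Psi(x+\beta)=A_\beta(x)\Psi(x)$ for large $\im x$. By F3 there is a solution $\Psi$ in the whole half-plane $\epsilon<h$ such that $\Psi^{-1}F$ is holomorphic and diagonal at $Z=0$, where $Z=e^{2\pi ix/\beta}$. Put
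$$A'(Z)=\Psi(x+\beta')^{-1}A_{\beta'}(x)\Psi(x).$$
The frame $\Psi^{-1}F$ reduces $A'$ to $D((\pm w+l\beta')/\beta)$. If the sign is minus, we interchange the coordinate axes.

Then $A'$ is a linearizable family with frequency $\beta'/\beta$ and parameter $w'=(w\pm l\beta')/\beta$. We call it the \emph{$n$-th monodromized family at $\rho$}. It is unique up to a gauge that is diagonal at $Z=0$. For $\rho=0$ one has $w'=w/\beta$.

The Lyapunov exponent is the growth rate of $A_\mu$ over bounded $\mu\in\Lambda$, per unit of $|k(\mu)|$. Therefore
\begin{equation}\label{scale}
L'(\epsilon/\beta,w')=L(\epsilon,w)/\beta.
\end{equation}

\subsection{Monodromization as an analytic map}\label{amb}
For $\rho=0$ the construction extends to families that are not linearizable.

Let $|w|<\alpha/4$. Seek a solution of $\Psi(x+\alpha)=A(x)\Psi(x)$ in the form $\Psi=D(wx/\alpha)Y$. Then $Y(x+\alpha)=J(x)Y(x)$, and $J=1+O(|z|^{1/2})$ for bounded $\re x$.

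For large $\im x$, interpolate linearly between $1$ and $J$ with a cut-off function of $\re x$. This turns the equation into a $\bar\partial$-equation near $Z=0$, with coefficient $O(|Z|^{c-1})$. Its Neumann series gives a solution $Y\to1$ that is holomorphic in $A$ and $w$. We normalize $\det Y=1$, and by F3 we correct $Y$ so that it extends to the rest of the half-plane.

The monodromy matrix $\Psi(x+1)^{-1}\Psi(x)$ is $\alpha$-periodic, and it tends to $D(-w/\alpha)$ as $Z\to0$. After the interchange of axes it is again a family, and \eqref{scale} holds. Near a given pair $(\alpha,A)$ it depends holomorphically on $A$. It also depends holomorphically on $\alpha$, as the substitution $x=\alpha\xi$ shows.

If $A$ is linearizable, then $\Psi^{-1}BD(wx/\alpha)\to1$ as $Z\to0$. So in that case $n$ such steps produce the $n$-th monodromized family at $0$.

\section{A priori estimates}
Call a family \emph{critical} if $\Gamma_d=L_0$ and $|\gamma_j|\le C_0L_0$ for all $j$, where $C_0\ge1$. In this section a constant is \emph{universal} if it depends only on $d$, $C_0$ and the bound on the partial quotients.

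\st{Proposition 3.1}{There are universal $\theta,M>0$ with the following property. Let $A$ be critical and linearizable, and let $\rho\in\Omega$ be real. For all $n\ge n_0$, the $n$-th monodromized family at $\rho$ can be chosen so that $\|A'\|\le M$ for $|Z|<e^3$, $|w'-w'(\rho)|<3\theta$. For fixed $\rho$, the number $n_0$ is uniform on compact sets of such families.}

We first bound a Toeplitz determinant by induction on scales. The bound yields one solution-generating row that is holomorphic in $w$, and its translates give the required gauge.

\subsection{Polynomial form}
Take an annulus of hyperbolic circles with slope $d$. Use the frame of F1 on it to extend the trivial bundle to a bundle $\mathcal E_w$ on the Riemann sphere. The cocycle then has a pole of order $d$ at infinity.

Write $\mathcal E_\rho=\mathcal O(j)\oplus\mathcal O(-j)$ with $j\ge0$. If $2j>d$, then $\mathcal O(j)$ is invariant. This is impossible: a holomorphic invariant line makes $L$ the modulus of an affine function, while $L(\epsilon,\rho)=d\epsilon^+$.

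So $\mathcal E_w(d)$ is globally generated and has $H^1=0$ for $w$ near $\rho$. Choose a nowhere vanishing section. The quotient by it is $\mathcal O(2d)$; lift the section of the quotient that vanishes only at infinity. The two sections form a unimodular frame over $\C$, holomorphic in $w$.

In this frame $A$ is a polynomial of degree at most $3d$, and we assume this from now on. The construction is locally uniform in $(\alpha,A)$.

\subsection{Toeplitz determinants}
Put $c_0=1/(4C_0)$ and $B_\sigma=B\diag(e^\sigma,e^{-\sigma})$. If $L_0(w)\le c_0\eta$, then $B$ is holomorphic for $\epsilon<-\eta/4$.

On the circle $\epsilon=-\eta$ consider the space $V_N$ of rows $\ell=\sum_{0\le j<N}c_j(ze^\eta)^{-j}$, with the norm $\|\ell B_\sigma\|_{L^2}$. Let $\Delta_N$ be the Gram determinant of its monomial basis.

Let $H^-$ be the space of $L^2$ rows with nonpositive frequencies. The space $W=H^-B_\sigma$ is the graph of a Hilbert--Schmidt operator $G$ on $H^-$, and $\log\Delta_N$ increases to
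$$K(w,\eta,\sigma)=\log\det(1+G^*G)\ge0.$$
The function $K$ is continuous. It is a limit of logarithms of Gram determinants of holomorphic vectors, so it is plurisubharmonic in $w$ and the complexified $\eta,\sigma$. In particular it is convex in $(\eta,\sigma)$. By F4, $\widehat K(w,\eta)=\inf_\sigma K$ is plurisubharmonic.

On the circle take the Wiener--Hopf factorization $B_\sigma=gU$. Here $U\in SU(2)$, and $g\in SL(2,\C)$ is holomorphic outside the circle, including at infinity. The rows of $(ze^\eta)^{-j}U$, $j\ge0$, form an orthonormal basis of $W$.

A change of $\eta$ or $\sigma$ replaces $W$ by $e^{t\mathcal N}W$, with $\mathcal N$ diagonal in the Fourier basis. The derivative of $K$ is then $2\operatorname{tr}\mathcal N(P_W-P_{H^-})$, where $P$ denotes orthogonal projection. Computing this trace in the Fourier basis gives
\begin{equation}\label{der}
-\partial_\eta K=\|U'\|_{L^2}^2,\qquad\partial_\sigma K=4s,\qquad s=\sum_kk\,|U^+_k|^2.
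\end{equation}
Here $U^\pm$ are the columns of $U$, the $U^\pm_k$ are their Fourier coefficients, and the prime is the angular derivative. The number $\pm s$ is the $\epsilon$-derivative, at the circle, of the mean of $\log|U^\pm|$.

\subsection{Passing to the limit}\label{lim}
Let $g$ be the factor for the circle $\epsilon=-4\eta$, and put $\widetilde A=g(qz)^{-1}Ag(z)$. On that circle $\widetilde A=U(qz)D(w)U(z)^{-1}$. At infinity $\widetilde A$ has a pole of order at most $3d$. Hence
\begin{equation}\label{bern}
\log\|\widetilde A\|\le L_0(w)+3d(\epsilon+4\eta),\qquad\epsilon\ge-4\eta.
\end{equation}

Consider any sequence of such data with $\eta\to0$ and $L_0(w)\le c_0\eta$. Choose $\beta=\beta_n$ comparable to $\eta$, and use the variable $x/\beta$. By \eqref{bern}, the matrices $\widetilde A_\beta$ and $\widetilde A_{\beta'}$ are locally bounded. Along a subsequence they converge to a commuting pair, and $\beta'/\beta$ converges to a number of bounded type.

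By F3, converging gauges make the first matrix equal to $1$. The second then becomes a converging sequence of periodic cocycles. By F1 and \eqref{scale}, the rescaled Lyapunov exponents converge to those of the limit.

\subsection{The estimate of $\widehat K$}

\st{Lemma 3.2}{If $\eta$ is small and $L_0(w)=c_0\eta$, then $\widehat K(w,\eta)\le\widehat K(w,4\eta)+C/\eta$ with a universal $C$.}

\demo Since $K\ge0$ is convex in $\sigma$, we can choose $\sigma$ with $K(w,4\eta,\sigma)\le\widehat K(w,4\eta)+1$ and $|s|\le1$. Let $g$ and $U=g^{-1}B_\sigma$ correspond to the circle $\epsilon=-4\eta$. We claim that for some numbers $s_0,s_1$
\begin{equation}\label{aff}
\log|U^\pm|=\pm(s_1\epsilon+s_0)+O(1),\qquad-3\eta\le\epsilon\le-\eta/2,
\end{equation}
with a universal error.

It suffices to check this along a sequence as in \S\ref{lim}. The limit has a constant positive exponent for $-4<\epsilon/\eta<-1/4$, so it is hyperbolic there. Hence the approximating pairs are reduced to constant diagonal matrices by frames that are bounded on a window of length $C\eta$.

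The frame $U$ also reduces them. So it differs from such a frame by $\diag(e^f,e^{-f})$, where $f'$ is invariant under $\Lambda$. Thus $f$ is affine in $x$. Moreover $\re(f(x+\beta)-f(x))$ is bounded, because the moduli of the multipliers of both frames are bounded above and below. This gives \eqref{aff} on the window. The identity $U(q^kz)=\widetilde A_kUD^{-k}$, $|k|\le C/\eta$, spreads it over the annulus.

The circle means $m_\pm(\epsilon)$ of $\log|U^\pm|$ are convex. At $\epsilon=-4\eta$ they vanish and have slopes $\pm s$, so $m_\pm\ge-1$. By \eqref{aff}, $m_++m_-=O(1)$. Therefore $U$ is bounded on the annulus in \eqref{aff}, and $\|U'\|\le C/\eta$ on the circle $\epsilon=-\eta$.

On that circle factor $U=g_1U_1$ with $U_1$ unitary. We have
$$g_1^{-1}(UU^*)'(g_1^*)^{-1}=g_1^{-1}g_1'+(g_1^{-1}g_1')^*,$$
and $g_1^{-1}g_1'$ has only negative frequencies. Hence $\|U_1'\|_{L^2}\le C/\eta$. By \eqref{der} and convexity, $K(w,\eta,\sigma)\le K(w,4\eta,\sigma)+3\eta\cdot C/\eta^2$. \qed

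\smallskip
Now put
$$k(\eta)=\sup\{\widehat K(w,\eta):\ L_0(w)\le c_0\eta/2,\ |\re w-\rho|\le\sqrt\eta\}.$$
Fix $\eta_*$ so large that $K(w,\eta_*,0)\le1$ near $\rho$. Consider the rectangle $L_0(w)\le c_0\eta/2$, $|\re w-\rho|\le\sqrt{2\eta}$. Let $\eta(w)$ be the bounded harmonic function equal to $\eta/2$ on its horizontal sides and to $\eta_*$ on its vertical sides.

The function $\widehat K(w,\eta(w))$ is subharmonic. On the horizontal sides Lemma 3.2 bounds it by $k(2\eta)+C/\eta$. For small $\eta$ we have $\eta(w)\le\eta$ when $|\re w-\rho|\le\sqrt\eta$, and $\widehat K$ decreases in $\eta$. So the maximum principle gives
$$k(\eta)\le k(2\eta)+C/\eta.$$

At a fixed small $\eta$, the same maximum principle bounds $k(\eta)$ uniformly on compact sets of families. Indeed, on the horizontal sides $B$ depends continuously on the family, by hyperbolicity. Summing over dyadic scales, we obtain for all small $\eta$
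\begin{equation}\label{Kb}
k(\eta)\le C_1/\eta,\qquad C_1\text{ universal}.
\end{equation}

\subsection{Construction of the gauge}
Take $\eta=\beta=\beta_n\le h/10$ and $N=\lceil1/\eta\rceil$. Let $\Delta$ be the disc $|w-\rho|\le c_0\eta/4\pi$.

\no1 By \eqref{Kb} and convexity in $\sigma$, there is a function $\sigma(w)$, holomorphic in $\Delta$, with $\log\Delta_N\le C_1/\eta+1$ on $\partial\Delta$. Factor the Gram matrix on $\partial\Delta$ as $\Theta\Theta^*$, with $\Theta$ holomorphic and invertible in $\Delta$. For a unit row $\xi$, the coefficient vector $\xi\Theta(w)^{-1}$ defines an element $\ell\in V_N$. It is holomorphic in $w$ and has norm one on $\partial\Delta$. Also $|\det\Theta(\rho)|\le e^{CN}$.

Let $g$ be the Wiener--Hopf factor for $w=\rho$ and the circle $\epsilon=-4\eta$. A Toeplitz determinant with a positive unimodular symbol is at least $1$. So the Gram determinant of $V_N$ for the norm $\|\ell g\|_{L^2(|z|=1)}$ is at least $e^{-CN}$. Since $\dim V_N=2N$, some $\xi$ gives $\|\ell(\cdot,\rho)g\|_{L^2(|z|=1)}\ge c$.

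\no2 Average $|\ell B_\sigma|^2$ on the circle $\epsilon=-\eta$ over $w\in\partial\Delta$. Let $\varphi(x)$, $x\in\R$, be the Poisson integral of the result at the point $e^{-2\eta}e^{2\pi ix}$. Its mean is $1$, so there is $z_0=e^{2\pi ix_0}$ with $|\ell g|^2(z_0,\rho)\ge c\varphi(x_0)$. Normalize $\ell$ so that $\varphi(x_0)=1$.

The row $z^N\ell B_\sigma$ is holomorphic inside the circle. By subharmonicity and Harnack's inequality, $|\ell B_\sigma|\le C(1+|x-x_0|/\eta)$ for $\epsilon=-2\eta$ and $w$ in the half-size disc $\frac12\Delta$.

Multiply $\ell$ by $N^{-1}\sum_{0\le j<N}(z_0/z)^j$, and rotate $z$ so that $z_0=1$. We get a polynomial row $\ell$ of degree at most $2N$ in $z^{-1}$ such that
\begin{equation}\label{sec}
|\ell B_\sigma|\le C\quad(-4\eta\le\epsilon\le-2\eta,\ w\in\tfrac12\Delta),\qquad|\ell g|(1,\rho)\ge c.
\end{equation}
By the maximum principle, $|\ell g|\le C$ for $w=\rho$ and $\epsilon\ge-4\eta$.

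Put $\ell^\mu(x)=\ell(x+\mu)A_\mu(x)$ for $\mu\in\Lambda$. Let $\mu,\nu$ have bounded coordinates in the basis $\beta,\beta'$. Then $\ell^\mu\wedge\ell^\nu$ is a Laurent polynomial of degree $O(N)$. It is bounded on the circle $\epsilon=-2\eta$, because $\ell^\mu B_\sigma=(\ell B_\sigma)(x+\mu)D(k(\mu)w)$. So it is bounded for $|\epsilon|\le10\eta$ and $w\in\frac12\Delta$.

\no3 Suppose that no universal $\theta,M$ exist. Take a sequence of data satisfying \eqref{Kb}, with $\eta\to0$, for which the conclusion fails with $\theta\to0$ and $M\to\infty$. Pass to the limit at $w=\rho$ as in \S\ref{lim}. By \eqref{sec}, the rows $\ell g$ have a nonzero limit.

The translates of this limit span a two-dimensional space at every point. Indeed, the set where they do not is analytic and invariant under a dense group of real translations. So it is empty or everything. In the second case their common kernel is an invariant line, which is impossible since the limit exponent is $d\epsilon^+$.

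Fix a closed rectangle $Q$ in the variable $x/\beta$, several periods wide and covering $-3.5\le\epsilon/\beta\le4$. On $Q$, each coordinate row is a finite combination of the limit translates with holomorphic coefficients. Form the same combinations of the $\ell^\mu$, and call the resulting matrix $\Phi(x,w)$. Then $\Phi g\to1$ on $Q$ for $w=\rho$.

The function $\det\Phi$ and the entries of $\Phi(x+\mu)A_\mu\operatorname{adj}\Phi(x)$, $\mu=\beta,\beta'$, are combinations of wedge products. So they are bounded for $w\in\frac12\Delta$. By Cauchy's estimate, $\det\Phi$ stays close to $1$ for $|w-\rho|\le c\beta$, and we normalize it to be $1$.

In the gauge $\Phi^{-1}$, both generators are bounded. The solution $F\diag(e^\sigma,e^{-\sigma})$ is bounded too, on the part of $Q$ where $\epsilon\le-2\eta$. These are exactly the gluing data that define $A'$. They converge along a subsequence, so by F3 we can choose $A'$ bounded on a fixed domain $|Z|<e^3$, $|w'-w'(\rho)|<c$. This contradiction proves Proposition 3.1. \qed

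\section{Unique continuation of relations between turning points}
Let $A(z,E)$ be holomorphic on a neighbourhood of $\{\epsilon_-\le\epsilon\le\epsilon_+\}\times\mathcal O$, where $\mathcal O\subset\C$ is a domain. Assume that $L>0$ there and that both boundary circles are hyperbolic. Let $\gamma_1\le\dots\le\gamma_d$ be the turning points between them.

\st{Proposition 4.1}{Let $H$ be holomorphic in $\mathcal O$. Suppose that $\sum n_j\gamma_j=\re H$ on a nonempty open set $U$, where $(n_j)\ne0$ is admissible on $U$. Put $r=\sum|n_j|$. Then for every $E\in\mathcal O$ there are indices $i_1,\dots,i_r$ with
$$\gamma_{i_1}(E)-\gamma_{i_2}(E)+\dots-\gamma_{i_r}(E)=\re H(E).$$}

We describe the zeros of the entries of $A_N$, and then count their resonances with subharmonic functions. We may replace $\mathcal O$ by a relatively compact subdomain, so that $c$ and $C$ do not depend on $E$.

\subsection{Chains of zeros}
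For a unit row $\ell$ and a unit column $e$, put $f_N=\ell A_Ne$. Near a hyperbolic circle, $f_N$ has boundedly many zeros, coming from the components of $\ell$ and $e$ in the invariant frame. We always move hyperbolic circles slightly to avoid them. For almost every $(\ell,e)$ this is possible near every $E$ outside a discrete set, which we remove from $\mathcal O$.

\st{Lemma 4.2}{For almost every $(\ell,e)$ and almost every $E$, there are points $y_1,\dots,y_d$ with $\log|y_j|=\gamma_j$ and the following properties.

{\rm (a)} Let $R$ be a large power of $2$, and let $R\le N\le e^{cR}$. After at most $CR$ points are deleted from each list, the zeros of $f_N$ can be matched with the points $q^{-m}y_j$, $0\le m<N$, with errors at most $e^{-cR}$.

{\rm (b)} The product of the $y_i$ between two hyperbolic circles of slopes $j<j'$ equals $\pm q^ke^{a_j-a_{j'}}$ for some $k\in\Z$.}

\demo \no1 Fix $\delta$ small compared with $\min L$. For fixed $A_n$, the set of $(\ell,e)$ with $|f_n|<e^{-\delta n}\|A_n\|$ has exponentially small measure. Apply F2, Fubini's theorem and the Borel--Cantelli lemma. For almost all $(\ell,e,E)$ and large $n$, we get $|f_n|\ge e^{n(L-2\delta)}$ outside a set of area $e^{-cn}$.

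Let $\mathcal Z$ be the set of zeros of $f_R$, $f_{R+1}$ and $f_{2R}$. By Jensen's formula it has $O(R)$ points. Put $\varrho=e^{-c_1R}$ with small $c_1$. By Harnack's inequality, at distance at least $\varrho$ from $\mathcal Z$ these three functions satisfy $|f_n|\ge e^{n(L-C\delta)}$.

Suppose all the points $q^jz$, $0\le j\le N$, are that far from $\mathcal Z$. Put $v_n=A_n(z)e$ and $p_n=A_R(q^{n-R}z)e$. For $R\le n\le N$, the directions of $v_n$ and $p_n$ differ by at most $e^{-R(2L-C\delta)}$.

To see this, it suffices to know that $A_R(q^{n-R}z)$ stretches $v_{n-R}$ by at least $e^{R(L-C\delta)}$, as it does $e$. For $n\le2R$ this follows from F2 and the bound on $f_{2R}(z)$. For larger $n$ it follows by induction from the bound on $f_{2R}(q^{n-2R}z)$. Consequently
\begin{equation}\label{prod}
f_N(z)=f_R(z)\prod_{j=0}^{N-R-1}\frac{f_{R+1}(q^jz)}{f_R(q^jz)}\,\bigl(1+O(Ne^{-RL})\bigr).
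\end{equation}

\no2 Let $N\le N_0=e^{c_2R}$, where $c_2\ll c_1$. Link $y,y'\in\mathcal Z$ if $|q^my-y'|\le3\varrho$ for some $|m|\le N_0$, and consider the classes generated by these links. Choose a point $y_*$ in each class. Every member of the class is $q^my_*+O(R\varrho)$ for a unique $m=O(RN_0)$, which we call its label.

Fix a class. Let $b(m)$ be the number of zeros of $f_R$ with label $m$. Let $e(m)$ be the number of zeros of $f_{R+1}$ with label $m$, minus $b(m)$. Put $S(m)=\sum_{j<m}e(j)$.

Apply the argument principle to \eqref{prod} on the components of the union of the $\varrho$-discs around the points $q^{-j}y$, $y\in\mathcal Z$. Each component carries a single class and label. The number of zeros of $f_N$ with label $m$ is therefore
$$b(m)+S(m+N-R)-S(m)\ge0.$$

This holds for all $R\le N\le N_0$. Hence $S$ is nondecreasing outside the support of $b$, which has $O(R)$ points. If $m_-<m<m_+$ are the nearest points outside that support, then $S(m_-)\le S(m)\le S(m_+)+b(m)$. So $S$ differs from a nondecreasing integer step function by a function of $\ell^1$-norm $O(R)$. The same bound holds for the sum over all classes.

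By hyperbolicity of the boundary circles, $f_{R+1}$ has exactly $d$ more zeros than $f_R$. So the step functions have $d$ unit jumps in total. A jump at $m$ defines a point $q^my_*$; call these points $y^R_1,\dots,y^R_d$. They satisfy (a) for the given $R$.

\no3 For divisors, write $X\sim X'$ if $X-X'$ is a sum of $O(R)$ terms $\pm([qz]-[z])$ and $O(R)$ terms $[z]-[z']$ with $|z-z'|\le e^{-cR}$. Step 2 shows that $Y^R=\sum[y^R_j]$ satisfies $Y^R\sim\operatorname{div}(f_{R+1}/f_R)$.

By \eqref{prod}, the divisor of $f_{2R+1}/f_{2R}$ is that of $f_{R+1}/f_R$ rotated by $q^{-R}$, up to moves of the second kind. Hence $Y^{2R}\sim Y^R$. Decompose these moves into paths from $Y^R$ to $Y^{2R}$. After renumbering, $y_j^{2R}=q^my_j^R+O(e^{-cR})$ with $|m|\le CR$.

Summing over dyadic $R$, we find points $y_j$ with $y^R_j=q^my_j+O(e^{-cR})$ and $|m|\le CR$. This proves (a).

Finally, on a hyperbolic circle $f_{R+1}/f_R$ equals the expanding multiplier times a coboundary, up to a factor $1+O(e^{-cR})$. Compare the winding numbers and the means of the logarithm on two such circles. There are $j'-j$ points $y_i$ between them, which gives $\log|y_j|=\gamma_j$. Their product is $\pm q^{k}e^{a_j-a_{j'}}(1+O(e^{-cR}))$ with $|k|\le CR$. Since $\alpha$ has bounded type, $k$ is the same for all large $R$. This gives (b). \qed

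\subsection{Proof of Proposition 4.1}
\no1 Fix a good pair $(\ell,e)$ and a small $\tau>0$. Consider the finitely many numbers $X=y_{i_1}y_{i_2}^{-1}\cdots y_{i_r}^{-1}e^{-H}$. At a point $E$, we say that $N=2^p$ has
\begin{itemize}
\item \emph{type} 0 if $|Xq^k-1|>2e^{-\tau N}$ for all $X$ and all $|k|\le rN$;
\item \emph{type} 1 if $|Xq^k-1|\le e^{-3\tau N}$ for some $X$ and some $|k|\le N/10$.
\end{itemize}
Shrink $U$ and add an imaginary constant to $H$. By Lemma 4.2(b), all large $N$ then have type 1 at almost every point of $U$.

A given pair $(X,k)$ leaves only boundedly many $p$ without a type. If two different $k$ do so for the same $X$, at scales $N\le N'$, then $N'\ge ce^{\tau N}$. So at almost every $E$, the $p$ without a type have density zero. By Fubini's theorem there is a sequence of scales $N$ that eventually have a type at almost every $E$.

\no2 For an $r$-tuple of zeros of $f_N$ put $P=\zeta_1\zeta_2^{-1}\cdots\zeta_r^{-1}e^{-H}-1$. Summing over all $r$-tuples, define
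$$S_N(\tau)=N^{-r}\sum\log\max(|P|,e^{-\tau N}),\qquad Q_N=\frac{S_N(\tau)-S_N(2\tau)}{\tau}.$$
Locally in $E$, no zeros cross the boundary circles. So the $S_N$ are subharmonic in $E$ and bounded above. The function $N^{r-1}Q_N$ lies between the number of tuples with $|P|\le e^{-2\tau N}$ and the number with $|P|\le e^{-\tau N}$.

Call a zero \emph{regular} if it is matched in Lemma 4.2(a) with $R\asymp N^{1/3}$. Fix all entries of a tuple but one, and let that one run over the regular zeros. Each chain is $c/N$-separated. So $|P|\le e^{-\tau N}$ occurs only $O(1)$ times, and the sum of the logarithms is at least $-CN$. There are only $O(N^{r/3})$ tuples with no regular entry. Hence the $S_N$ are bounded below at almost every point.

Now use Lemma 4.2(a) with $R\asymp\tau N$, so that the errors are at most $e^{-4\tau N}$. There are $O(\tau N)$ unmatched zeros.

In type 0, every tuple with $|P|\le e^{-\tau N}$ contains an unmatched zero. By the preceding count, $Q_N\le C\tau+o(1)$.

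In type 1, at least $cN^{r-1}$ choices of $m_1,\dots,m_r\in[0,N)$ have the prescribed alternating sum. At most $C\tau N^{r-1}$ of them involve a deleted point. So $Q_N\ge c-C\tau$. For small $\tau$ the two ranges of $Q_N$ are separated.

\no3 By compactness of subharmonic functions, along a subsequence $Q_N$ converges locally almost everywhere to a difference of two subharmonic functions. This limit belongs to $W^{1,1}_{\rm loc}$ and omits an interval of values. On each small disc it therefore lies on one side of that interval almost everywhere.

Since $\mathcal O$ is connected, a diagonal subsequence eventually has type 1 almost everywhere in $\mathcal O$. Then $|X|=1$ for some $X$, which is the assertion. By continuity of the $\gamma_j$ it holds for every $E$. \qed

\section{A compact set invariant under monodromization}
Assume that Theorem 1.2 is false. Take a linearizable family satisfying (N) whose order $d$ is least, among all frequencies of bounded type.

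\subsection{Criticality}\label{crit}
Suppose a linearizable family of order $d$ satisfies (N) and has $\gamma_1<\gamma_d$ at a real point. Restrict $w$ to a neighbourhood of that point, and $z$ to a disc whose boundary separates the turning points. This gives a linearizable family of smaller order satisfying (N), which is impossible. So $\gamma_1=\gamma_d$ on the real axis.

By Lemma 2.1(i), a holomorphic rescaling $z\mapsto ze^{f(w)}$ achieves $\Gamma_d=L_0$. It preserves (N). The subharmonic function $L_0-\gamma_1\ge0$ now vanishes on the real axis, so it is $O(|\im w|)$ on a smaller disc. Thus our family is critical.

Take $\theta,M$ from Proposition 3.1. Decrease $\theta$ so that $\theta<1/(40C_0)$.

\subsection{Slopes of the turning points}
Let $\rho\in\Omega$ be real. By Proposition 3.1, F1 and \eqref{scale}, the functions $\eta^{-1}\Gamma_j(\rho+\eta w)$ are equicontinuous on compact sets as $\eta\to0$. They are superharmonic in each half-plane and are $O(|\im w|)$.

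By Green's formula, $\eta^{-1}\int_0^\pi\Gamma_j(\rho\pm\eta e^{i\phi})\sin\phi\,d\phi$ is monotone in $\eta$. For any limit function this quantity is constant, so the limit is harmonic, hence linear, in each half-plane. Therefore
$$\eta^{-1}\gamma_j(\rho+\eta w)\to c_j^\pm(\rho)L_0(w),\qquad\pm\im w\ge0.$$

By Baire's theorem there is a residual set $\mathcal G$ of real $\rho$ at which $\gamma_j(w)/L_0(w)\to c_j^\pm(\rho)$ as $w\to\rho$ arbitrarily within each half-plane. The slopes are continuous at such points.

Choose a point of $\mathcal G$ with the largest number of strict inequalities $c_j^\pm<c_{j+1}^\pm$. In a neighbourhood of it, the corresponding inequalities $\gamma_j<\gamma_{j+1}$ hold off the real axis. No other strict inequalities between slopes occur on $\mathcal G$ there.

Fix one half of this neighbourhood. Let $(n_j)$ have zero sum and be constant on the groups of equal slopes. Then $\sum n_j\gamma_j$ is harmonic and vanishes on the real axis, so $\sum n_jc_j^\pm(\rho)$ is real analytic in $\rho$. If it equals a constant $b$, then $\sum n_j\gamma_j=bL_0$, and (N) applies. Otherwise it is algebraic at only countably many points.

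So we can choose $\rho_*\in\mathcal G$ such that the numbers $c_j^\pm=c_j^\pm(\rho_*)$ have the property
\begin{itemize}
\item[(T)] every integer combination of the $c_j^+$, or of the $c_j^-$, whose coefficients have zero sum is zero or transcendental.
\end{itemize}

\subsection{The set $\K$}
Let $\Pi=\{|z|\le e,\ |w|\le\theta\}$ and $\Pi'=\{|z|<e^2,\ |w|<2\theta\}$. Let $\mathbb B$ be the Banach space of matrix functions continuous on $\Pi$ and holomorphic inside.

Let $\K$ be the set of pairs $(\alpha,A)$ such that:
\begin{itemize}
\item the partial quotients of $\alpha$ obey the original bound;
\item $A$ is a linearizable family on $\Pi'$ with $\|A\|\le M+1$;
\item $\gamma_j=c_j^\pm L_0$ for $\pm\im w\ge0$.
\end{itemize}
By Lemma 2.1(iii) and F1, $\K$ is compact in $\R\times\mathbb B$.

It is nonempty. Recentre our family at $\lambda\in\Lambda$, monodromize $n$ times, and take a limit as $n\to\infty$ using Proposition 3.1. Then let $\lambda\to\rho_*$.

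If $c_1^+=c_d^+$ and $c_1^-=c_d^-$, then $\gamma_1=L_0/d$ on $\K$. This is not superharmonic, contrary to Lemma 2.1(ii). So, replacing $w$ by $-w$ if necessary, we can fix $j$ with $c_j^+<c_{j+1}^+$. Put
$$\varphi=j\Gamma_d-d\,\Gamma_j.$$
On $\K$ we have $\varphi=\kappa L_0$ in the upper half-disc. Here $\kappa>0$, and $\kappa$ is transcendental by (T).

\subsection{The phase}
For families near $\K$ and $w$ near $w_1=i\theta/2$, put
$$\mathfrak b=d\,a_j-j\,a_d-(d-j)a_0,\qquad a_0=-2\pi iw.$$
Then $\re\mathfrak b=\varphi$. Define the \emph{phase} $t=-\mathfrak b(w_1)/2\pi i-\kappa w_1$. It is defined modulo $\Lambda$ and is locally holomorphic in $A$. Also
\begin{equation}\label{imt}
2\pi\im t=\varphi(w_1)-\kappa L_0(w_1).
\end{equation}
On $\K$, the phase is real and $\mathfrak b=-2\pi i(\kappa w+t)$ in the whole upper half-disc. So recentring at $\lambda$ replaces $t$ by $t+\kappa\lambda$.

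The equation $y(x+\alpha)=e^{-a}z^{-j}y(x)$ has the solution $\exp(-ax/\alpha-\pi ijx(x/\alpha-1))$. Computing $y(x)/y(x+1)$, we see that one step of monodromization replaces $a_j$ by $a_j/\alpha+\pi ij(1/\alpha-1)$. The terms linear in $j$ cancel in $\mathfrak b$. So on $\K$ one step replaces $t$ by $t/\alpha$.

\subsection{The dynamical system}
Fix $n_0$ as in Proposition 3.1 for $\K$, with $\beta_{n_0}\le1/4$. Near a point of $\K$, compose $n_0$ of the maps of \S\ref{amb}, and then apply a fixed gauge that brings the image of that point to norm at most $M$.

The resulting map is holomorphic in $(\alpha,A)$. On a small neighbourhood it takes values bounded by $M+1$ on $\Pi'$, so it sends points of $\K$ to $\K$. We extend it to all nearby $A\in\mathbb B$ with $A(0,w)=D(w)$ by first dividing $A$ by $\sqrt{\det A}$.

Cover $\K$ by finitely many closed sets $\K_p$. Each lies in the domain of such a map $\mathcal R_p$ and of a holomorphic branch $t_p$ of the phase. Let $\mathcal X$ be the compact space of sequences $\omega=(\alpha_n,A_n,p_n)_{n\in\Z}$ with
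$$(\alpha_n,A_n)\in\K_{p_n},\qquad(\alpha_{n+1},A_{n+1})=\mathcal R_{p_n}(\alpha_n,A_n).$$
From now on the subscript of $A$ denotes time, and $T$ is the shift.

Put $t_n=t_{p_n}(\alpha_n,A_n)$, and let $b_n\in[c,1/4]$ be the number $\beta_{n_0}$ for $\alpha_n$. Then
$$t_{n+1}=t_n/b_n+e_{n+1},\qquad e_{n+1}\in\Z+\alpha_{n+1}\Z.$$
The two integer coefficients of $e_{n+1}$ are winding numbers of continuous functions. They are locally constant, and so take finitely many values. We call $(p_n,e_n)$ the \emph{symbol} at time $n$.

Put $b^{(m)}=b_0\cdots b_{m-1}$ and
$$X_m=t_0-b^{(m)}t_m\in\Z+\alpha_0\Z.$$
We regard $X_m$ as a pair of integers. It is determined by $\alpha_0$ and $e_1,\dots,e_m$, and $|k(X_m)|\le C/b^{(m)}$. Since $\alpha_0$ has bounded type, we obtain:
\begin{itemize}
\item[(P)] given $\alpha_0$, the value of $X_m$ and the value of $t_0$ up to an error $b^{(m)}$ determine each other up to boundedly many choices.
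\end{itemize}

\section{Entropy and unstable manifolds}
Let $\A$ be the $\sigma$-algebra generated by all the $\alpha_n$. We write $H$ for entropy and $I$ for mutual information.

\subsection{An invariant measure}

\st{Lemma 6.1}{There is a $T$-invariant probability measure on $\mathcal X$ with $H(X_m\mid\A)\ge m$ for all $m$.}

\demo \no1 We first find, for each small $\delta$, at least $c/\delta$ points of $\K$ with a common frequency and $\delta$-separated phases.

Fix $(\alpha,A)\in\K$ with phase $t$. Recentre it at a small $\lambda\in\Lambda$. By Proposition 3.1, monodromization brings it into $\K$, and from then on we follow the maps $\mathcal R_p$. At a level $n$ divisible by $n_0$, its phase is
$$t^\lambda=(t+\kappa\lambda+\mu^\lambda)/\beta_n,\qquad\mu^\lambda\in\Lambda.$$
For $n$ large, depending on $\lambda$, we have $|k(\mu^\lambda)|\le C/\beta_n$.

The lattices $\mathcal L_n=\{(\mu/\beta_n,\ \beta_nk(\mu)):\mu\in\Lambda\}$ are unimodular and stay in a compact set. The vector $(\kappa\lambda/\beta_n,0)$ has a bounded representative modulo $\mathcal L_n$ whose first coordinate is $t^\lambda-t^0$.

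Since $\kappa$ is not an eigenvalue of a rational $2\times2$ matrix, there are arbitrarily small $\lambda_0\in\Lambda$ with $\kappa\lambda_0\notin\mathbb Q\Lambda$. Take $\lambda_0$ so small, and then $n$ so large, that the above applies to all $\lambda=l\lambda_0$ with $0\le l\le C\delta^{-3}$.

By Dirichlet's principle, for some $1\le l_0\le C\delta^{-2}$ the vector $(\kappa l_0\lambda_0/\beta_n,0)$ has a representative $(u,u^*)$ with $|u|,|u^*|\le\delta$. Here $u\ne0$. As $n$ grows, $u$ expands and $u^*$ contracts. So at some later level $\delta\le|u|\le C\delta$.

For $1\le l\le1/\delta$ and $\lambda=ll_0\lambda_0$, the number $t^\lambda-t^0-lu$ is then the first coordinate of a bounded vector of $\mathcal L_n$. There are boundedly many such vectors, and one of them serves for $c/\delta$ values of $l$. This gives the required points.

\no2 Follow these points for $N$ steps, where $b^{(N)}\asymp\delta$, and give them equal weights. By (P), $H(X_N)\ge N\log4-C$.

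Given the frequency, $X_N$ is determined by the $X_m$ of consecutive blocks of length $m$ and by $O(m)$ further symbols. So the average of $H(X_m\circ T^n)$ over $n<N$ is at least $m\log4-o(1)$ as $\delta\to0$.

Average the measures over $n<N$ and take a weak limit. Conditional entropy is concave, and it is upper semicontinuous because $X_m$ is locally constant. The limit is invariant and has the required property. \qed

\subsection{A deformation with nonreal phase}

\st{Proposition 6.2}{There are $\omega\in\mathcal X$ and linearizable families $\widetilde A_{-n}\in\mathbb B$, $n\ge0$, with frequencies $\alpha_{-n}$, such that $\mathcal R_{p_{-n}}$ maps $\widetilde A_{-n}$ to $\widetilde A_{-n+1}$,
$$\|\widetilde A_{-n}-A_{-n}\|\to0,\qquad\im t_{p_0}(\alpha_0,\widetilde A_0)>0.$$
Moreover, $\sup_n\|\widetilde A_{-n}-A_{-n}\|$ can be taken arbitrarily small.}

\demo Assume the contrary. We use the measure of Lemma 6.1. Fix a small $\delta>0$, and then a small $\chi>0$.

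\no1 \emph{Unstable manifolds.} The derivatives in $A$ of the maps $\mathcal R_{p_n}$ are compact operators. Apply Oseledets' theorem for such cocycles \cite{GQ}. For small $\chi$, there are no exponents in $(0,10\chi]$ outside an invariant set of measure $\delta$.

Off that set there is an equivariant splitting $v=v^u+v^c$, with $v^u$ in a finite-dimensional space. There are also Lyapunov norms $\|v\|_n=\max(\|v^u\|_n,\|v^c\|_n)$ and numbers $\ell_n,r_n>0$ such that:
\begin{itemize}
\item $\|v\|\le2\|v\|_n\le\ell_n\|v\|$, and $\ell_n,r_n$ change by a factor at most $e^\chi$ per step;
\item the derivative expands $v^u$ by at least $e^{9\chi}$, and $v^c$ by at most $e^\chi$;
\item the nonlinear part of the map is $(\chi/10)$-Lipschitz on the ball $\|v\|_n\le r_n$.
\end{itemize}

Consider backward orbits $A_{-n}+v_{-n}$ of the same maps with $\|v_{-n}\|_{-n}\le r_0e^{-2\chi n}$. By the Lyapunov--Perron contraction, those close to $\omega$ are parametrized holomorphically by $u=v_0^u$.

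The points $u$ for which all these families are linearizable form an analytic set. Indeed, by \eqref{rec} the $B_k$ can have poles only at fixed points $w$, and linearizability means that their principal parts vanish.

The phase is real at $u=0$. If it were not constant near $0$ on this analytic set, it would take values with positive imaginary part arbitrarily close to $0$. So by our assumption it is constant near $0$.

\no2 \emph{The fine past determines the phase.} Let $\omega'\in\mathcal X$ have the same frequencies as $\omega$, and the same symbols at all times $n\le0$. Put $v_n=A_n'-A_n$, and suppose that
\begin{equation}\label{chart}
\|v_{-n}\|_{-n}\le r_{-n}\quad\text{for all }n\ge0.
\end{equation}
The cone $\|v^u\|_n\ge\|v^c\|_n$ is forward invariant, and vectors in it expand by at least $e^{8\chi}$. Until a vector enters the cone it expands by at most $e^{2\chi}$. Hence for $n\le J$
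\begin{equation}\label{cone}
\|v_{-n}\|_{-n}\le\max\bigl(e^{-8\chi n}\|v_0\|_0,\ e^{2\chi J}\|v_{-J}\|_{-J}\bigr).
\end{equation}

We claim that there are measurable $\varrho(\omega)>0$ and $J_0(\omega,m)$ with the following property. If also $\|v_0\|\le\varrho$, and $\|v_{-J}\|\le e^{-5\chi J}$ for some $J\ge J_0$, then
\begin{equation}\label{tclose}
|t_0-t_0'|\le b^{(m)}.
\end{equation}
Otherwise take a limit of counterexamples $\omega'$ with $J\to\infty$. By \eqref{cone}, the limit lies on the manifold of step 1, with $u$ small. All its families belong to $\K$, so it lies on the analytic set. Then $t_0'=t_0$, which is a contradiction.

\no3 \emph{A partition.} The set of pairs $(\alpha_0,A_0)$ occurring in $\mathcal X$ has finite box dimension. To see this, fix the symbols on $[-n,0]$, and fix $\alpha_0$ up to $2^{-n}$. There are at most $C^n$ choices.

Each $\mathcal R_p$ is Lipschitz into the space of bounded holomorphic functions on $\Pi'$, whose balls are precompact in $\mathbb B$. So the image of a ball of radius $r\ge2^{-n}$ is covered by $C$ balls of radius $r/2$. After $n$ steps we obtain $C^n$ balls of radius $C2^{-n}$.

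Choose $r_*>0$ so that $\mathcal S=\{r_0/\ell_0\ge r_*\}$ has measure at least $1-2\delta$. Choose $\varrho_*>0$ so that $\varrho\ge\varrho_*$ outside a further set of measure $\delta$. Let the partition $\Q$ record the following data:
\begin{itemize}
\item the symbol at time $0$, and a cell of diameter $\varrho_*$ containing $A_0$;
\item on $\mathcal S$, the first return time $N$ to $\mathcal S$, and a cell of diameter $r_*e^{-CN}$ containing $A_0$.
\end{itemize}
Here $e^{C-2\chi}$ exceeds the Lipschitz constants of the $\mathcal R_p$.

By Kac's lemma and the finite dimension, $H(\Q)<\infty$. For almost every $\omega\in\mathcal S$, equality of the frequencies and of the $\Q$-names at all times $n\le0$ implies \eqref{chart}.

\no4 \emph{Counting information.} Write $\Q_{\le n}$ and $\Q_{(n,n']}$ for the names over these time intervals. For a stationary process of finite entropy, $I(\Q_{(0,m]};\Q_{\le0}\mid\A)=o(m)$. By Lemma 6.1 we can therefore fix a large $m$ with
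$$H(X_m\mid\A,\Q_{\le0})\ge0.9\,m.$$

Take $J$ so large that $J_0(\omega,m)\le J$ outside a further set of measure $\delta$. Let $Y$ be a cell of diameter $e^{-10\chi J}$ containing $A_0$, from a partition with $H(Y)\le C\chi J$. This $C$ depends only on the box dimension.

Let $J\le n\le2J$, and apply \eqref{tclose} and (P) at time $n$. Outside a set of measure $4\delta$, the data $\A$, $\Q_{\le n}$ and $Y$ determine $X_m\circ T^n$ up to boundedly many choices. In any case $X_m$ takes at most $C^m$ values. So
$$H(X_m\circ T^n\mid\A,\Q_{\le n},Y)\le C+C\delta m\le0.4\,m.$$

Hence $I(\Q_{(n,n+m]};Y\mid\A,\Q_{\le n})\ge m/2$. Sum this over $n=J,J+m,\dots\le2J$. The chain rule gives $J/2\le H(Y)\le C\chi J$, which is false for small $\chi$. \qed

\section{Proofs of the main theorems}
\subsection{Proof of Theorem 1.2}
Take the families $\widetilde A_{-n}$ of Proposition 6.2. They are close to $\K$, so they have order $d$. By \eqref{scale}, their turning points are rescalings of functions $\widetilde\gamma_i$ defined on the whole $w$-plane. Since $\widetilde A_{-n}-A_{-n}\to0$ and $\K$ is compact, F1 gives
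\begin{equation}\label{inf}
\widetilde\gamma_i(w)=c_i^\pm L_0(w)+o(|w|),\qquad w\to\infty,\quad\pm\im w\ge0.
\end{equation}

Each $\widetilde A_{-n}$ satisfies (N). Indeed, suppose that $\sum n_i\widetilde\gamma_i-bL_0$ is constant on an open set on which $(n_i)$ is admissible. If $(n_i)=0$, then $b=0$. Otherwise apply Proposition 4.1 to $\widetilde A_{-n'}$ in a half-disc, and let $n'\to\infty$. By \eqref{inf}, $b$ is an alternating sum of $r$ of the numbers $c_i^+$, or of the $c_i^-$. By (T), it is zero or transcendental.

By the minimality of $d$ and \S\ref{crit}, $\widetilde\gamma_1=\widetilde\gamma_d$ on the whole real axis. So $\widetilde\varphi=j\widetilde\Gamma_d-d\,\widetilde\Gamma_j$ vanishes there.

In the upper half-plane, $\widetilde\varphi-\kappa L_0$ is subharmonic by Lemma 2.1(i), and it is $o(|w|)$ by \eqref{inf}. The Phragm\'en--Lindel\"of principle gives $\widetilde\varphi\le\kappa L_0$. But $\widetilde\varphi(w_1)>\kappa L_0(w_1)$, by \eqref{imt} and Proposition 6.2. This contradiction proves the theorem. \qed

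\subsection{Proof of Theorem 1.1}
The set $\Sigma$ is compact and has no isolated points. Suppose it contains an open interval $\mathcal I$. Let $d$ be the degree of $v$, and put
$$A(z,E)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.$$

\no1 For $\im E>0$, let $m(x,E)$ be the Weyl function with $\im m>0$ and
$$m(x+\alpha)=E-v(x)-1/m(x).$$
It is analytic in $x$, by hyperbolicity. By F5, the Lyapunov exponent vanishes on $\mathcal I$. Kotani's theorem \cite{Si,AJ} then says that, for almost every $x$, the function $m(x,\cdot)$ continues holomorphically through $\mathcal I$ to the lower half-plane, with $\im m>0$.

These continuations are locally uniformly bounded. So the Fourier coefficients of $m$ in $x$ continue too, and the two-constants theorem shows that they still decay exponentially. Thus $m$ is holomorphic in $(x,E)$ near $\R\times\mathcal I$.

The functions $m$ and $\overline{m(\bar x,\bar E)}$ define two distinct invariant lines, whose multipliers have winding number zero. Solving the homological equation, we obtain a holomorphic frame near $|z|=1$ that reduces $A$ to $D(w(E))$.

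Here $L_0(w(E))$ is the Lyapunov exponent $L(E)$ of \eqref{eq}. So $w$ is real on $\mathcal I$ and nonconstant. Near some point of $\mathcal I$ we can use $w$ as the parameter.

Use this frame to glue the unit disc to the annulus $1\le|z|<e^h$, with $h$ large, and apply F3. We obtain a linearizable family of order $d$. For nonreal $E$, its turning points are the positive turning points of $A(\cdot,E)$.

\no2 This family satisfies (N). Suppose that $\sum n_j\gamma_j-bL(E)$ is constant on an open subset of, say, the upper half-plane, with $(n_j)$ admissible. If $(n_j)=0$, then $b=0$, so assume $(n_j)\neq0$.

In the upper half-plane, $L(E)$ is positive and harmonic, and the unit circle is hyperbolic with slope zero. Apply Proposition 4.1 in arbitrarily large subdomains, with $\epsilon_-=0$ and $\epsilon_+$ large. For every $E$ in the half-plane, $bL(E)+{\rm const}$ is then an alternating sum of $r$ turning points.

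As $E\to i\infty$, we have $L(E)=\log|E|+O(1)$, and each $\gamma_j(E)$ equals $d^{-1}\log|E|+O(1)$. So the alternating sums are bounded, and $b=0$.

We have constructed a linearizable family satisfying (N), contrary to Theorem 1.2. Hence $\Sigma$ has empty interior and is a Cantor set. \qed

\end{document}
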